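\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Edge effects for arbitrary perturbations of the mean and variance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Real symmetric and complex Hermitian random matrices are considered in which the mean is arbitrary, and the entries have arbitrary variances between two positive constants and uniformly integrable fourth powers. Gaussian noise with any bounded covariance may be added. A variational problem produces a centre, a scale and a sequence of parameters. We show that whenever the scale tends to zero, the largest eigenvalues follow a universal law determined by these parameters. The laws form a compact family containing the Tracy--Widom law and all the critical laws of eigenvalue separation, and the variances alone can produce every member. For Gaussian matrices the hypothesis holds exactly when the largest eigenvalue fluctuates less than a single entry, so in that regime the list of limit laws is complete. A weakly coupled border is shown to give laws outside the family.
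\end{abstract}
\maketitle

\section{Introduction}

The largest eigenvalue of a random matrix decides the stability of a linear system with random interactions, and fixes the ground state energy of the spherical spin glass. For the Gaussian orthogonal and unitary ensembles (GOE and GUE) its fluctuations follow the Tracy--Widom laws \cite{TW}, as they do for Wigner matrices under an optimal tail condition \cite{LY}. It has been known since \cite{KTJ} that a change in the mean can detach this eigenvalue from the rest of the spectrum. The critical laws at the point of separation were found in \cite{BBP,Pe} for complex Gaussian matrices, and by Bloemendal and Vir\'ag \cite{BV} for real ones.

Bassler, Forrester and Frankel \cite{BFF} bordered the GUE by a row and column with a different mean and variance. They obtained the same critical kernel whichever of the two caused the separation, and proposed that it is universal. Their analysis left aside several borders, a negative mean, and real matrices. Behind it lies a broader question. If all means and variances can be chosen freely, which laws can the largest eigenvalues have, and how is the law read off from the data?

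Earlier answers cover parts of this question. For constant variances, the Tracy--Widom law holds at a regular edge \cite{LS,KY}, and the deformed GUE is studied in \cite{CP}. For general variances and decaying correlations it was proved by Alt, Erd\H os, Kr\"uger and Schr\"oder \cite{AEKS}, who also treat internal edges. They assume that the solution of the Dyson equation is bounded. This has to be checked model by model, and it fails at eigenvalue separation. Critical finite rank perturbations of the mean are treated by Liu and Zou \cite{LZ} when the variances in every row have the same sum; see \cite{GHLZ} for the location of the outliers in that setting. Such a condition excludes separation caused by the variances. Here we impose no assumption on the structure of the mean or of the variances, or on the shape of the spectrum.

Let $\beta=1$ for real symmetric and $\beta=2$ for complex Hermitian $N\times N$ matrices. When $\beta=1$ all vectors and matrices are real. With $e_{ij}$ the matrix units, let $\{\Delta_\alpha\}$ consist of $\sqrt{2/\beta}\,e_{ii}$, of $(e_{ij}+e_{ji})/\sqrt\beta$ for $i<j$, and, if $\beta=2$, of $\mathrm i(e_{ij}-e_{ji})/\sqrt2$. Thus each $\alpha$ has a position $(i,j)$. For independent standard Gaussians $g_\alpha$, the matrix $G=\sum g_\alpha\Delta_\alpha$ is the GOE or GUE. We study sequences of matrices
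\begin{equation}\label{model}
H=A+X+Z,\qquad X=\sum_\alpha\xi_\alpha\Delta_\alpha .
\end{equation}
Here $A$ is any deterministic self-adjoint matrix. The $\xi_\alpha$ are independent and centred, with $\E\xi_\alpha^2\ge1/K$ for a constant $K$, and their fourth powers are uniformly integrable over $\alpha$ and along the sequence. The matrix $Z$, which may be zero, is centred Gaussian and independent of $X$, with $\E(\Tr QZ)^2\le K\Tr Q^2$ for self-adjoint $Q$. In particular every Gaussian matrix whose covariance is bounded above and below is included. Put $\cS[B]=\E(X+Z)B(X+Z)$. After enlarging $K$ we have $K^{-1}\Tr B\le\cS[B]\le K\Tr B$ for $B\ge0$, where scalars stand for multiples of the identity.

The parameters come from the problem
\begin{equation}\label{var}
E=\max_{\rho\ge0,\ \Tr\rho=1}\Big\{\Tr A\rho+2\Tr\big(\rho^{1/2}\cS[\rho]\rho^{1/2}\big)^{1/2}\Big\}.
\end{equation}
This is the dual of Lehner's formula \cite{Leh} for the edge of the spectrum; see \cite{CY}. For a maximiser $\rho$, let $p_1\ge\dots\ge p_N$ be the square roots of the eigenvalues of $\rho\,\cS[\rho]$, and set
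\begin{equation}\label{par}
\sigma=\Big(\sum_ip_i^3\Big)^{1/3},\qquad\theta_i=p_i/\sigma .
\end{equation}
For a Wigner matrix, $E\sim2\sqrt N$, $\sigma\sim N^{-1/6}$ and $\theta_i\sim N^{-1/3}$. In general $\theta$ lies in
\[
\cT=\Big\{\theta_1\ge\theta_2\ge\dots\ge0:\ \sum\theta_i^3\le1\Big\},
\]
which is compact in the supremum norm. Let $\cT_0$ be the dense subset of finitely supported sequences with $\sum\theta_i^3=1$. For $\theta\in\cT_0$, let $\Theta$ be the diagonal matrix of its nonzero terms and put
\begin{equation}\label{Y}
Y_\theta=\sqrt T\,G-T\Theta^{-1}-m,\qquad T=\sum\theta_i^2,\quad m=\sum\theta_i .
\end{equation}
Write $\cA_\theta$ for the law of the eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $Y_\theta$, the list being continued by $-\infty$.

We show that $\cA_\theta$ extends continuously to $\cT$. The point $\theta=0$ gives the Airy process, and the critical laws of \cite{BV} are affine images of other members. For $\beta=2$, kernels with finitely or infinitely many parameters of this kind appear in \cite{BP,AFM,Di}. Our main result (Theorem \ref{main}) is that
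\begin{equation}\label{res}
\sigma\to0\ \text{ and }\ \theta\to\theta^\infty\qquad\text{imply}\qquad\Big(\frac{\lambda_j(H)-E}{\sigma}\Big)_{j\ge1}\Longrightarrow\cA_{\theta^\infty}.
\end{equation}
So the mean, the variances and the correlations act on the edge only through \eqref{var} and \eqref{par}. For Gaussian matrices $\sigma\to0$ holds if and only if the fluctuations of $\lambda_1$ tend to zero. Some such condition is needed, since fluctuations of order one can retain the law of a single entry.

The limit laws are constructed in Section 2. Section 3 proves \eqref{res} for matrices with a Gaussian component, a device going back to \cite{Jo}, and Section 4 removes that component. No local law is used, and no estimate depends on $N$. Section 5 treats special cases, among them the bordered ensembles of \cite{BFF}.

\section{The limit laws}

We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_q$ for the Schatten norms. With $\nu=2/\beta-1$, a self-adjoint $Q$ satisfies
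\begin{equation}\label{contr}
\sum_\alpha\Delta_\alpha Q\Delta_\alpha=\Tr Q+\nu Q,\qquad\sum_\alpha\Delta_\alpha\Tr(Q\Delta_\alpha)=\frac2\beta Q .
\end{equation}
For $\theta\in\cT$ define
\begin{equation}\label{psi}
\psi_\theta(u)=u^2\int\frac{\mu_\theta(dy)}{1+uy},\qquad\mu_\theta=\Big(1-\sum\theta_i^3\Big)\delta_0+\sum\theta_i^3\delta_{\theta_i}.
\end{equation}
The map $\theta\mapsto\mu_\theta$ is continuous and injective. On $\cT_0$ we have $\psi_\theta(u)=Tu-m+\sum\theta_i/(1+u\theta_i)$.

\subsection{A priori bounds}
When $Y_\theta<z$, put $R=(z-Y_\theta)^{-1}$ and
\[
\gamma_1=\Tr R-\frac{z+m}T,\qquad\gamma_2=\Tr R^2+\frac1T,\qquad\gamma_k=\Tr R^k\quad(k\ge3).
\]
Let $\mathcal O\subset\mathbb R^3$ be the open set where $\gamma_3>0$ and $\gamma_2>100\gamma_3^{2/3}$. The following lemma uses the method of characteristics, as in \cite{SW,AH}.

\begin{lemma}\label{apriori}
Let $\eps>0$. For each sufficiently large $u$ there are constants $C,T_0$ and a compact set $\mathcal K\subset\mathcal O$ with the following property. If $\theta\in\cT_0$, $T\ge T_0$ and $|z-\psi_\theta(u)|\le1/C$, there is an event $\Omega$ of probability at least $1-\eps$ on which $Y_\theta<z$ and $(\gamma_1,\gamma_2,\gamma_3)\in\mathcal K$. Moreover, for every vector $e$,
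\begin{equation}\label{mom}
\E\,1_\Omega\,(e^*Re)^{12}\le C\,(e^*\Theta e/T)^{12}.
\end{equation}
\end{lemma}

\begin{proof}
Take $u\ge1$ and put $a=\psi_\theta'(u)$, $b=\psi_\theta''(u)/2$, $\delta=b^{2/3}/a$. By \eqref{psi}, $\max(1/2,2ub)\le a\le2u$ and $(1+u)^{-3}\le b\le1$. Hence $\delta\le u^{-2/3}$. Implied constants in this proof are absolute.

Let $B_s$ be matrix Brownian motion with $B_T=\sqrt TG$. Put $R_s=(z_s+m+T\Theta^{-1}-B_s)^{-1}$ and $h_k=\Tr R_s^k$, where $dz_s=h_1ds$ and $z_0=Tu-m$. It\^o's formula and \eqref{contr} give
\begin{align*}
dR_s&=R_s\,dB\,R_s+\nu R_s^3\,ds,& dh_2&=2\Tr(R_s^3dB)+(h_2^2+3\nu h_4)\,ds,\\
dh_1&=\Tr(R_s^2dB)+\nu h_3\,ds,& dh_3&=3\Tr(R_s^4dB)+(3h_2h_3+6\nu h_5)\,ds.
\end{align*}
Initially $R_0\le\Theta/T$, $z_0+Th_1=\psi_\theta(u)$, $h_2=(T-a)/T^2$ and $h_3=b/T^3$. Set $\tau=1/h_2$, $\kappa=h_3\tau^3$ and $\bar\tau=T-s+a$. At $s=0$, both $\tau-\bar\tau$ and $\log(\kappa/b)$ tend to zero as $T\to\infty$.

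Stop the process when $|\tau-\bar\tau|=a/2$ or $|\log(\kappa/b)|=1$. Until then
\[
\|R_s\|=O(b^{1/3}/\bar\tau),\qquad h_k=O(b^{k/3}/\bar\tau^k)\quad(k\ge3),\qquad\int\|R_s\|^2ds=O(\delta).
\]
The drift of $\tau-\bar\tau$ is $O(\tau^2h_4+\tau^3h_6)$, with integral $O(\delta^2a)$. Its quadratic variation is $O(\int\tau^4h_6\,ds)=O(\delta^3a^2)$. In $\log\kappa=\log h_3-3\log h_2$ the drift terms $3h_2$ cancel, and the remaining drift and the rate of quadratic variation are $O(\|R_s\|^2)$. By Doob's inequality the process stops before time $T$ with probability $O(\delta)$.

Next, $z_T=\psi_\theta(u)+\int_0^T(T-s)\,dh_1$. The stopped integral has $L^2$ norm $O(\delta^{3/2}a/b^{1/3})$, while $\|R_T\|=O(b^{1/3}/a)=O(1)$. The stopped increment of $h_1$ is $O(1)$ in $L^2$. So for large $u$, outside an event of probability $\eps$, the process does not stop, $|z-z_T|\,\|R_T\|\le1/2$, and $\gamma_1$ is bounded. Then $Y_\theta<z$ and $\frac23R_T\le R\le2R_T$. It follows that $\gamma_2\asymp1/a$ and $\gamma_3\asymp b/a^3$, so $\gamma_2/\gamma_3^{2/3}\asymp1/\delta$ is large. This gives $\mathcal K$.

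Finally, $\log e^*R_se$ has drift and rate of quadratic variation $O(\|R_s\|^2)$. The exponential martingale bound gives \eqref{mom}.
\end{proof}

\subsection{Dependence on the parameters}
Fix $z$. By a \emph{test function} we mean a smooth function of finitely many $\gamma_k$ which vanishes unless $(\gamma_1,\gamma_2,\gamma_3)$ lies in some compact subset of $\mathcal O$. We give it the value zero unless $Y_\theta<z$. It is then a bounded smooth function of the matrix, since $0\le\gamma_k\le\gamma_2^{k/2}$ for $k\ge3$.

We now move the source along a path, an idea used at a regular edge in \cite{LS}. The tool is an iterated loop equation (compare \cite{BH}).

\begin{prop}\label{lip}
For each test function $\varphi$ there is $C$ such that $U(\theta)=\E\varphi$ satisfies $|U(\theta)-U(\theta')|\le C\|\theta-\theta'\|_\infty$ on $\cT_0$.
\end{prop}

\begin{proof}
For the moment let the $\theta_i\in(0,1]$ be unconstrained. We first show that every test function $f$ satisfies
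\begin{equation}\label{diagbd}
\E|f|R_{ii}\le C/T .
\end{equation}
View $Y_\theta$ as its $i$th minor bordered by a Gaussian column, and let $r_j$ be the eigenvalues of the resolvent of the minor at $z$. Block inversion gives $(R^2)_{ii}=R_{ii}^2(1+T\sum r_j^2|\zeta_j|^2)$, where the $\zeta_j$ are standard real or complex Gaussians independent of the minor. Since $(R^2)_{ii}\le\|R\|R_{ii}$, we get
\[
TR_{ii}\le\|R\|\Big(T^{-1}+\sum r_j^2|\zeta_j|^2\Big)^{-1}.
\]
On the support of $f$ we have $\|R\|^2\le\gamma_2/100$. By interlacing, $\gamma'=T^{-1}+\sum r_j^2$ is then bounded below and $r_j^2\le\gamma'/99$. Given such a minor, the Laplace transform at $y$ of the last bracket is at most $(1+2y\gamma'/99)^{-99/2}$. So its inverse has mean at most $2/\gamma'$, and \eqref{diagbd} follows.

For a finite formal sum $\Psi=\sum_{k\ge1}f_kR^k$ with test function coefficients, put $[\Psi]_k=f_k$ and $\langle\Psi\rangle=\sum f_k\gamma_k$. Define a linear map on such sums by
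\[
\cD(fR^k)=f\sum_{l=1}^k\gamma_lR^{k+1-l}+\nu kfR^{k+1}+\frac2\beta\sum_ll\,\frac{\partial f}{\partial\gamma_l}R^{k+l+1}.
\]
Note that $[\cD\Psi]_1=\langle\Psi\rangle$. Multiply $T\Theta^{-1}=\sqrt TG+R^{-1}-(z+m)$ by $\Psi$ and integrate by parts in $G$, using \eqref{contr}. The result is
\begin{equation}\label{loop}
\theta_i^{-1}\E\Psi_{ii}=T^{-1}\E[\Psi]_1+\E(\cD\Psi)_{ii}.
\end{equation}
Write $\varphi_k=\partial\varphi/\partial\gamma_k$, and let $\Phi=\sum k\varphi_kR^{k+1}$ be the gradient of $\varphi$ with respect to the matrix. Then $[\Phi]_1=0$. Five applications of \eqref{loop}, followed by \eqref{diagbd}, give
\begin{equation}\label{expand}
T\theta_i^{-2}\,\E\Phi_{ii}=\E\langle\Phi\rangle+\theta_i\E\langle\cD\Phi\rangle+\theta_i^2\E\langle\cD^2\Phi\rangle+O(\theta_i^3).
\end{equation}

Put $y=(z+m)/T$. We differentiate $U$, allowing for the dependence of $Y_\theta$, $\gamma_1$ and $\gamma_2$ on $T$ and $m$. We then substitute $\sqrt TG=z+m-R^{-1}+T\Theta^{-1}$, and use $\E\Tr\Theta^{-1}\Phi=\E\Tr\cD\Phi$ from \eqref{loop}. This gives
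\[
\frac{\partial U}{\partial\theta_i}=\frac T{\theta_i^2}\E\Phi_{ii}-\E\Big(\Tr\Phi+\frac{\varphi_1}T\Big)+\theta_i\,\E\Big(y\Tr\Phi-\frac{\Tr R^{-1}\Phi}T-\Tr\cD\Phi+\frac{2y\varphi_1}T-\frac{2\varphi_2}{T^2}\Big).
\]
In general $\langle\Psi\rangle=\Tr\Psi-y[\Psi]_1+[\Psi]_2/T$. So the first bracket equals $\langle\Phi\rangle$. Also
\[
[\cD\Phi]_1=\Tr\Phi+\varphi_1/T,\qquad[\cD\Phi]_2=\langle R^{-1}\Phi\rangle=\Tr R^{-1}\Phi-y\varphi_1+2\varphi_2/T,
\]
which shows that the second bracket equals $-\langle\cD\Phi\rangle$. The first two terms of \eqref{expand} therefore cancel, leaving
\[
\partial U/\partial\theta_i=\theta_i^2\,\E\langle\cD^2\Phi\rangle+O(\theta_i^3).
\]

Join $\theta$ to $\theta'$ by the path on which each $\theta_i^3$ is linear. The function $U$ is continuous as a coordinate tends to zero, because the corresponding row decouples. Since $\sum\theta_i^3$ is constant on the path, the leading terms sum to zero. The remainder is at most $C\sum\max(\theta_i,\theta_i')|\theta_i^3-\theta_i'^3|\le6C\|\theta-\theta'\|_\infty$.
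\end{proof}

\begin{prop}\label{family}
The map $\theta\mapsto\cA_\theta$ extends to a weakly continuous map from $\cT$ to laws on $[-\infty,\infty)^{\mathbb N}$. Under each $\cA_\theta$ the first coordinate is finite and has no atoms.
\end{prop}

\begin{proof}
Every $\theta\in\cT$ is a limit of points of $\cT_0$ with $T\to\infty$: truncate it, shrink it slightly, and append many small equal terms. Take $z=\psi_\theta(u)$ with $u$ from Lemma \ref{apriori}, and a test function $0\le\chi\le1$ equal to one on $\mathcal K$. Then $\liminf\E\chi\ge1-\eps$ along that sequence. By Proposition \ref{lip} the same holds along any sequence in $\cT_0$ tending to $\theta$. On the support of $\chi$ we have $z-\gamma_2/\gamma_3\le\lambda_1<z$, so $\lambda_1$ is tight.

The power sums of order at least three are continuous and separate points on the compact set $\{r_1\ge r_2\ge\dots\ge0,\ \sum r_j^2\le C\}$. By the Stone--Weierstrass theorem, a continuous function of $\lambda_1,\dots,\lambda_k$ can be uniformly approximated on the support of $\chi$ by polynomials in $\gamma_3,\gamma_4,\dots$. The product of such a polynomial with $\chi$ is a test function. So Proposition \ref{lip} gives convergence in law along every sequence in $\cT_0$ tending to $\theta$, and hence the continuous extension.

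At $\theta=0$ we may use $n$ terms equal to $n^{-1/3}$. The matrix is then $n^{1/6}(G-2\sqrt n)$, so $\cA_0$ is the Airy process and has no atoms.

Suppose $\theta_1>0$. Fix $x_0$, approximate $\theta$ with $T\to\infty$, and apply Lemma \ref{apriori} with $z>x_0+1$. Let $\lambda_j'$ be the eigenvalues of the minor without the first row. By interlacing, with probability $1-\eps$ we have $\lambda_1'<z$, the quantity $\sum(z-\lambda_j')^{-1}-m/T$ is bounded, and $\sum(z-\lambda_j')^{-2}$ is bounded above and below. Condition on such a minor. Then $\lambda_1$ is the zero on $(\lambda_1',\infty)$ of the secular function
\[
q(x)=q_1(x)-\frac{|\zeta_1|^2}{x-\lambda_1'},\qquad q_1(x)=\frac1{\theta_1}+\frac{x+m}T-\frac{G_{11}}{\sqrt T}-\sum_{j\ge2}\frac{|\zeta_j|^2}{x-\lambda_j'} .
\]
Outside probability $\eps$ we have $q_1(z)\le C$, $q'(z)\le C$ and $|\zeta_1|^2\ge1/C$. Suppose in addition that $|\lambda_1-x_0|\le\delta$, with $\delta$ small. Since $q_1$ increases, $\lambda_1-\lambda_1'=|\zeta_1|^2/q_1(\lambda_1)\ge C^{-2}$. Hence $x_0>\lambda_1'$ and $q'$ is bounded between $x_0$ and $\lambda_1$, so $|q(x_0)|\le C'\delta$. But $q(x_0)$ is a quadratic polynomial in Gaussians with variance bounded below. By the Carbery--Wright inequality \cite{CW} this has probability $O(\sqrt\delta)$. Letting $\delta\to0$ and then $\eps\to0$ excludes an atom at $x_0$.
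\end{proof}

\subsection{An arbitrary source}
Let $D$ be self-adjoint and $T>0$. Let $E_*$ be the minimum of $x+T\Tr(x-D)^{-1}$ over $x>\lambda_1(D)$, attained at $w_*$. Write the eigenvalues of $T(w_*-D)^{-1}$ as $\sigma_*\theta_*$ with $\theta_*\in\cT_0$. Their squares sum to $T$, so in an eigenbasis of $D$
\begin{equation}\label{source}
D+\sqrt T\,G\overset{\rm d}=E_*+\sigma_*Y_{\theta_*}.
\end{equation}

\begin{lemma}\label{recentre}
Let $D$, $T$ and $w>\lambda_1(D)$ vary along a sequence with $T\|(w-D)^{-1}\|$ bounded. Suppose that
\[
f(u)=w+Tu+T\Tr(w+Tu-D)^{-1}\to\psi_\theta(u)
\]
for all rational $u$ in an interval $[0,c]$. Then $(E_*,\sigma_*,\theta_*)\to(0,1,\theta)$ and $(w_*-w)/T\to0$.
\end{lemma}

\begin{proof}
With $y_j$ the eigenvalues of $T(w-D)^{-1}$, we have $f''(u)=2\sum y_j^3(1+uy_j)^{-3}$. A second difference of $f$ shows that $\sum y_j^3$ is bounded. So the functions $f$ are analytic and uniformly bounded near $[0,c]$, and they converge there with all derivatives. Since $\psi_\theta(0)=\psi_\theta'(0)=0$ and $\psi_\theta''(0)=2$, the minimiser $u_*=(w_*-w)/T$ tends to zero. Thus $E_*=f(u_*)\to0$ and $\sigma_*^3=f''(u_*)/2\to1$. The higher derivatives at $u_*$ show that the moments of $\mu_{\theta_*}$ tend to those of $\mu_\theta$.
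\end{proof}

\section{Matrices with a Gaussian component}

From now on $E,\sigma,\theta$ refer to \eqref{var} and \eqref{par}. Constants do not depend on $N$ or $A$.

\subsection{The variational problem}

\begin{lemma}\label{EL}
Let $\rho$ be a maximiser in \eqref{var} and $L=\cS[\rho]$. Then $\rho>0$, and there is $M>0$ with
\begin{equation}\label{MDE}
M^{-1}+A+\cS[M]=E,\qquad\rho=MLM .
\end{equation}
Conversely, if $M,\rho>0$ and $\Tr\rho=1$ solve \eqref{MDE} for some number $E$, then $\rho$ is a maximiser and $E$ is the maximum.
\end{lemma}

\begin{proof}
For $\rho>0$ we have $2\Tr(L^{1/2}\rho L^{1/2})^{1/2}=\min_{M>0}\Tr(\rho M^{-1}+LM)$, with the minimum attained when $MLM=\rho$. So the function in \eqref{var} equals $\min_M\Tr\rho(A+M^{-1}+\cS[M])$. It is concave, with gradient $A+M^{-1}+\cS[M]$ at the minimising $M$. A singular $\rho$ is not a maximiser, since moving a distance $\eps$ towards $1/N$ gains order $\sqrt\eps$ and loses $O(\eps)$. A positive $\rho$ is a maximiser exactly when the gradient is scalar, and the scalar is then the maximum.
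\end{proof}

The $p_i$ are the eigenvalues of $P=L^{1/2}ML^{1/2}$. Both $L$ and $\sum p_i^2=\Tr\rho L$ lie between $1/K$ and $K$. Hence
\begin{equation}\label{sizes}
\|M\|_3\le K\sigma,\qquad p_1^3\le\sigma^3\le Kp_1,\qquad p_1\asymp\|M\| .
\end{equation}

\subsection{The reference ensemble}
Put $t=1/(2K)$ and $\cS_0[B]=\cS[B]-t\Tr B$. This map preserves positivity. For each $\alpha$ choose a function $x_\alpha$ of a standard Gaussian $g_\alpha$, with uniformly bounded first and second derivatives, having mean zero, variance $v_\alpha=\E\xi_\alpha^2-t$ and third moment $\E\xi_\alpha^3$. To do this, let $h(g)$ be a centred, smoothed version of $(g-y)_+$, with $y$ so large that its skewness exceeds the modulus of all the required values. Then take a suitable multiple of $(1-\lambda)g+\lambda h(g)$ with $0\le\lambda\le1$. With $G$ independent of everything else, set
\[
X_0=\sum_\alpha x_\alpha\Delta_\alpha+Z,\qquad H_0=A+X_0,\qquad H'=H_0+\sqrt t\,G .
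\]
Thus $H'=A+Z+\sum\xi_\alpha'\Delta_\alpha$, where the $\xi'_\alpha$ are independent and have the same first three moments as the $\xi_\alpha$.

For a self-adjoint matrix $B$, let $\omega(B)>\lambda_1(B)$ solve $\Tr(\omega-B)^{-2}=2/t$. This function is smooth, and its gradient is positive with trace one. Now let $B=A'+\sqrt sX_0$, with $A'$ deterministic and $0\le s\le1$. Put $\bar\omega=\E\omega$ and $\eta=\omega-\bar\omega$. For $z>\bar\omega$ define
\begin{equation}\label{Rdef}
R(z)=(z+\eta-B)^{-1},\qquad\bar R(z)=\E R(z).
\end{equation}
The random shift makes the following bounds hold surely:
\begin{equation}\label{sure}
\Tr R^2\le2/t,\qquad\|R\|\le1/\ell\qquad\text{whenever }z\ge\bar\omega+\ell .
\end{equation}

\begin{lemma}\label{dyson}
If $\ell\ge1$ and $z\ge\bar\omega+\ell$, then $(z-A'-s\cS_0[\bar R])\bar R=1+\cE$ with $\|\cE\|_{3/2}\le C\ell^{-2/3}$.
\end{lemma}

\begin{proof}
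In this proof only, enlarge the family $\{\Delta_\alpha\}$ so that $X_0=\sum x_\alpha\Delta_\alpha$, with $x_\alpha=g_\alpha$ and $v_\alpha=1$ for the indices representing $Z$. The enlarged family satisfies
\begin{equation}\label{bessel}
\Big\|\sum c_\alpha\Delta_\alpha\Big\|_2^2\le C\sum|c_\alpha|^2 .
\end{equation}
Put $\cS_1[Q]=\sum v_\alpha\Delta_\alpha Q\Delta_\alpha$. This equals $\cS_0[Q]-t\nu Q$ for self-adjoint $Q$, and $\|\cS_1[Q]\|\le C\|Q\|_1$. We use the Gaussian covariance formula
\begin{equation}\label{cov}
\operatorname{Cov}(f_1,f_2)=\int_0^1\E\,\nabla f_1(g)\cdot\nabla f_2(ug+\sqrt{1-u^2}\,\tilde g)\,du .
\end{equation}
Applied twice in the variable $g_\alpha$, it gives uniformly bounded functions $\tau_\alpha,\tau_\alpha'$ of $g_\alpha$ such that
\[
\E x_\alpha f=\E\tau_\alpha\partial_\alpha f,\qquad\E(\tau_\alpha-v_\alpha)f=\E\tau_\alpha'\partial_\alpha f,\qquad\partial_\alpha=\partial/\partial x_\alpha .
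\]
For the added indices $\tau_\alpha'=0$. We have $\partial_\alpha R=\sqrt sR(\Delta_\alpha-\omega_\alpha)R$, where $\omega_\alpha=\Tr\Delta_\alpha\nabla\omega$ and $\sum\omega_\alpha^2\le C$. From $(z-A')\bar R=1+\sqrt s\,\E X_0R-\E\eta R$ we obtain
\begin{multline*}
\cE=-\E\eta R-st\nu\bar R^2-s\sum_\alpha\E\tau_\alpha\omega_\alpha\Delta_\alpha R^2\\
+s\sum_\alpha\E\tau_\alpha'\Delta_\alpha\partial_\alpha(R\Delta_\alpha R)+s\big(\E\cS_1[R]R-\cS_1[\bar R]\bar R\big).
\end{multline*}
Take the trace against a matrix $J$ with $\|J\|_3\le1$. By \eqref{sure}, $\|R\|_2\le C$ and $\|RJ\|_2\le\|R\|_6\le C\ell^{-2/3}$. It suffices to bound each term using one factor $\|RJ\|_2$ and any number of factors $\|R\|_2$.

The first term is a covariance, and $|\nabla\Tr RJ|\le C\|R\|_2\|RJ\|_2$, so \eqref{cov} applies. The second is immediate, and the third follows from \eqref{bessel}. For the fourth we use, for the original indices,
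\[
\sum_\alpha|\Tr\Delta_\alpha Q_1\Delta_\alpha Q_2|^2\le C\prod_l\|Q_l\|_2^2,\qquad\sum_\alpha|\Tr\Delta_\alpha Q_1\Delta_\alpha Q_2\Delta_\alpha Q_3|\le C\prod_l\|Q_l\|_2 .
\]
Indeed, each term of the first trace is a product of an $(i,i)$ and a $(j,j)$ entry, or of two entries at $(i,j)$ or $(j,i)$. Each term of the second has one further entry at $(i,j)$ or $(j,i)$, and Cauchy--Schwarz applies.

By \eqref{cov}, the last term is an average of
\[
\sum_{\alpha,\alpha'}v_\alpha c_{\alpha'}\Tr\Delta_\alpha R(\Delta_{\alpha'}-\omega_{\alpha'})R\Delta_\alpha\tilde R(\Delta_{\alpha'}-\tilde\omega_{\alpha'})\tilde RJ,
\]
where the $c_{\alpha'}$ are bounded and a tilde denotes a second copy. In the parts containing $\omega_{\alpha'}$ or $\tilde\omega_{\alpha'}$, sum over $\alpha'$ first. They become $\Tr\cS_1[R\Xi R]\tilde R\Xi'\tilde RJ$ with $\|\Xi\|\|\Xi'\|\le C$, which is bounded as required. The remaining part is covered by
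\[
\Big|\sum_{\alpha,\alpha'}v_\alpha c_{\alpha'}\Tr\Delta_\alpha Q_1\Delta_{\alpha'}Q_2\Delta_\alpha Q_3\Delta_{\alpha'}Q_4\Big|\le C\prod_l\|Q_l\|_2,
\]
a Hilbert--Schmidt analogue of the crossing estimate in \cite{BBH}. To prove it, insert the singular value decompositions of the $Q_l$, with singular values $s^l_a$. The sum becomes $\sum s^1_as^2_bs^3_cs^4_d\,k_{(da),(bc)}k'_{(ab),(cd)}$, where the matrices $k$ and $k'$ have bounded operator norm by \eqref{bessel}. The matrix with entries $|k_{(da),(bc)}|^2$ therefore has bounded row and column sums, and so bounded norm. This gives $\sum s^1_as^2_bs^3_cs^4_d|k_{(da),(bc)}|^2\le C\prod\|Q_l\|_2$. The same holds for $k'$, and Cauchy--Schwarz completes the proof.
\end{proof}

\subsection{The resolvent of $H_0$}
The next result does not require $M$ to come from \eqref{MDE}. This freedom is used in Section 4.

\begin{prop}\label{global}
There are constants $c_0,\sigma_0>0$ with the following property. Suppose that $\sigma\le\sigma_0$, that $M>0$ and $K^{-1}\le L\le K$, and that
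\[
M^{-1}+A+\cS_0[M]=w,\quad\cS_0[MLM]\le L-t,\quad\Tr MLM\le1,\quad\|M\|_3\le K\sigma .
\]
Let $L_1$ solve $L_1=1+\cS_0[ML_1M]$, and put $\ell=c_0/\sigma$. Then for $B=H_0$ we have $\bar\omega\le w-\ell$. For $w\le z\le w+2\ell$ the matrix $D=z-w+\cS_0[M-\bar R]$ satisfies $\|D-(z-w)L_1\|=O(\sigma)$, and
\begin{equation}\label{Q}
\bar R=M-MDM+Q,\qquad\|Q-MDMD(M^{-1}+D)^{-1}\|_1=O(\sigma^{5/3}).
\end{equation}
Moreover $\E\Tr R(w)^3=O(\sigma^3)$ and $\E\Tr R(w)^2=\Tr ML_1M+O(\sigma^2)$.
\end{prop}

\begin{proof}
Constants in this proof are independent of $c_0$, and $\sigma_0$ is chosen after $c_0$. We interpolate by
\[
B_s=A+(1-s)\cS_0[M]+\sqrt sX_0,\qquad D=z-w+s\cS_0[M-\bar R].
\]
The map $\mathcal J_s[D]=s\cS_0[MDM]$ preserves positivity and sends $L$ to at most $(1-t/K)L$. So $1-\mathcal J_s$ has a bounded inverse in operator norm, and $L_s=(1-\mathcal J_s)^{-1}[1]\le L/t$.

At $s=0$ we have $(w-B_0)^{-1}=M$, with $\Tr M^2\le1/t$ and $\|M\|\le K\sigma$. This gives $\bar\omega\le w-2\ell$ if $c_0$ is small. Let $[0,s_*]$ be the largest initial interval of $[0,1]$ on which $\bar\omega\le w-\ell$. On it, Lemma \ref{dyson} reads $(M^{-1}+D)\bar R=1+\cE$.

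Suppose $\|D\|\le1/(2K\sigma)$. Then $\tilde M=(M^{-1}+D)^{-1}$ has $\|\tilde M\|_3\le2K\sigma$, and $\bar R=M-MDM+Q$ with $Q=MDMD\tilde M+\tilde M\cE$. By H\"older's inequality,
\[
\|\tilde M\cE\|_1\le C\sigma\ell^{-2/3},\qquad\|Q\|_1\le C\sigma^3\|D\|^2+C\sigma\ell^{-2/3}\le C\sigma .
\]
Also $D=z-w+\mathcal J_s[D]-s\cS_0[Q]$, so $\|D-(z-w)L_s\|\le C\|Q\|_1$. Hence $\|D\|\le C\ell\le1/(4K\sigma)$ if $c_0$ is small. At $s=0$ we have $D=z-w$, so by continuity these estimates hold on all of $[0,s_*]$. They give $\|Q\|_1\le C\ell^2\sigma^3$ and
\[
\Tr\bar R(z)=\Tr M-(z-w)\Tr ML_sM+O(\ell^2\sigma^3),\qquad w\le z\le w+2\ell .
\]

Let $r_j\le1/\ell$ be the eigenvalues of $R(w)$. The second difference of $\Tr R(z)$ with step $\ell$ is
\[
2\ell^2\sum_j\frac{r_j^3}{(1+\ell r_j)(1+2\ell r_j)}\ge\frac{\ell^2}3\Tr R(w)^3 .
\]
Therefore $\E\Tr R(w)^3\le C\sigma^3$. The first difference now gives $\E\Tr R(w)^2=\Tr ML_sM+O(\ell\sigma^3)$, and $\Tr ML_sM\le1/t$.

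By Markov's inequality there is an outcome with $\Tr R(w)^2\le3/(2t)$ and $\|R(w)\|\le C_1\sigma$. Put $y=w-\bar\omega$. For this outcome $2/t=\sum r_j^2(1-yr_j)^{-2}$, which forces $y\ge1/(8C_1\sigma)$. Choose $c_0<1/(16C_1)$. Then $\bar\omega\le w-2\ell$ at $s_*$, and so $s_*=1$.
\end{proof}

\subsection{The edge of $H'$}
Consider a matrix $A+Z+\sum\xi_\alpha\Delta_\alpha$ lying below $z$, with resolvent $R$ at $z$. For $\alpha$ at position $(i,j)$ put $r_\alpha=(R_{ii}R_{jj})^{1/2}$, and define
\begin{equation}\label{V}
V_1=\sigma^2\Tr R^2,\qquad V_2=\sum_kR_{kk}^2,\qquad V_3=\sigma^{-3}\sum_kR_{kk}^3,\qquad V_4=\sum_\alpha\xi_\alpha^6r_\alpha^6 .
\end{equation}

\begin{prop}\label{divisible}
If $\sigma\to0$ and $\theta\to\theta^\infty$, then \eqref{res} holds for $H'$. For every $\eps>0$ there are $x$ and $C$ such that eventually, with probability at least $1-\eps$, we have $H'<z:=E+x\sigma$, $V_1,V_2,V_3\le C$ and $V_4\le10^{-7}$.
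\end{prop}

\begin{proof}
Take $M,L$ from Lemma \ref{EL} and $w=E-t\Tr M$. Since $\cS_0[\rho]=L-t$, Proposition \ref{global} applies with $L_1=L/t$. Let $z=w+tu/\sigma$ with $0\le u\le2c_0/t$. The definition of $D$ gives $\Tr\rho D=z-w+\Tr(L-t)(M-\bar R)$, while \eqref{Q} gives $\Tr L(M-\bar R)=\Tr\rho D-\Tr LQ$. Together with $D=uL/\sigma+O(\sigma)$, these show that
\[
z+t\Tr\bar R(z)=E+\Tr LQ=E+\frac{u^2}{\sigma^2}\Tr\frac{P^3}{1+uP/\sigma}+o(\sigma)=E+\sigma\psi_\theta(u)+o(\sigma).
\]

The left side is the mean of $\Gamma=z+\eta+t\Tr R(z)$. The gradient of $\Gamma$ with respect to $H_0$ is $(1-t\Tr R^2)\nabla\omega+tR^2$. We use the Poincar\'e inequality, which follows from \eqref{cov}. By \eqref{sure} and Proposition \ref{global}, both $\E\Tr R^4$ and $\E(\Tr R^3)^2$ are $O(\sigma^4)$. So $1-t\Tr R(z)^2$ has variance $O(\sigma^4)$. Its mean is $O(\sigma^2)$, because $\Tr ML_1M=1/t$. Hence $\operatorname{Var}\Gamma=O(\sigma^4)$, and $(\Gamma-E)/\sigma\to\psi_{\theta^\infty}(u)$ in probability.

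Condition on $H_0$. Apply \eqref{source} and Lemma \ref{recentre} to the source $(H_0-E)/\sigma$, with $T=t/\sigma^2$ and base point $(w+\eta-E)/\sigma$, passing to almost surely convergent subsequences. We find that $(H'-E)/\sigma$ is conditionally distributed as $E_*+\sigma_*Y_{\theta_*}$, where $(E_*,\sigma_*,\theta_*)\to(0,1,\theta^\infty)$ in probability. Proposition \ref{family} gives \eqref{res}.

Now take $u$ from Lemma \ref{apriori} and $x=\psi_{\theta^\infty}(u)$. Apply that lemma to $Y_{\theta_*}$ at the point $(x-E_*)/\sigma_*$. On its event $\Omega$ we have $H'<E+x\sigma$ and $V_1\le C$. Write $R^0=R(w)$ for the matrix \eqref{Rdef}. The resolvent of $H_0$ at the minimiser is at most $2R^0$ with probability tending to one, and we include this condition in $\Omega$. By \eqref{mom}, the resolvent $R$ of $H'$ satisfies
\[
\E[1_\Omega R_{kk}^q\mid H_0]\le C(R^0_{kk})^q,\qquad1\le q\le12 .
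\]
Since $\sum_k(R^0_{kk})^q\le\Tr(R^0)^q$, the means of $1_\Omega V_2$ and $1_\Omega V_3$ are bounded. H\"older's inequality gives
\[
\E1_\Omega V_4\le C\sum_\alpha\E(1+x_\alpha^6)(R^0_{ii}R^0_{jj})^3 .
\]
By \eqref{sure}, each $\log R^0_{kk}$ is $C$-Lipschitz in $x_\alpha$. Integrating first over $x_\alpha$, we may therefore drop the factor $1+x_\alpha^6$ at the cost of a constant. What remains is at most $C\E(\Tr(R^0)^3)^2\to0$. Markov's inequality finishes the proof.
\end{proof}

\section{General entries and the soft edge limit}

\subsection{Matching three moments}
We compare $H$ with $H'$ by moment matching \cite{TV}, in the interpolating form of \cite{KY}. In place of a local law, the quantities \eqref{V} are built into the observable.

Fix $x$, and put $z=E+x\sigma$. Let $F$ be a fixed smooth function of $V_1,\dots,V_4$ and of finitely many $\sigma^k\Tr R^k$, $k\ge3$. Assume that it vanishes unless $V_1,V_2,V_3\le C_1$ and $V_4\le10^{-6}$. We set $F=0$ unless the matrix lies below $z$. Then $F$ is a bounded smooth function of $\xi=(\xi_\alpha)$.

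\begin{prop}\label{swap}
If $\sigma\to0$, then $\E F(\xi)-\E F(\xi')\to0$.
\end{prop}

\begin{proof}
We condition on $Z$; all bounds are uniform in it. Define
\[
b_k=\sigma+R_{kk}+\sigma^{-3}R_{kk}^2+R_{kk}^{-1}\sum_{\alpha\ni k}\xi_\alpha^6r_\alpha^6,\qquad\kappa_i=\sum_kb_k\frac{|R_{ik}|^2}{R_{ii}},
\]
where $\alpha\ni k$ means that $k$ occurs in the position of $\alpha$. Let $\mathcal G$ be the set where the matrix lies below $z$ and $V_1,\dots,V_4$ are bounded by a large constant. On $\mathcal G$ we have $\|R\|\le C/\sigma$, $R_{kk}\le C\sigma$ and $\sum_k(b_k-\sigma)R_{kk}\le C$. Using $|R_{ik}|^2\le R_{ii}R_{kk}$ and $(R^2)_{kk}\le\|R\|R_{kk}$, we obtain
\[
\kappa_i\le C,\qquad\sum_i\kappa_iR_{ii}=\sum_kb_k(R^2)_{kk}\le C/\sigma .
\]
By Cauchy--Schwarz, $\sum_i\kappa_iR_{ii}^2\le(\sum\kappa_iR_{ii})^{1/2}(\sum\kappa_iR_{ii}^3)^{1/2}\le C\sigma$. Hence on $\mathcal G$
\begin{equation}\label{sum}
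\sum_\alpha r_\alpha^4\le C,\qquad\sum_\alpha r_\alpha^4(\kappa_i+\kappa_j)\le C\sigma .
\end{equation}

Fix $\alpha$ at position $(i,j)$, write $\partial=\partial/\partial\xi_\alpha$, and work on the support of $F$. We have $\|R^{1/2}\Delta_\alpha R^{1/2}\|\le2r_\alpha$. From $\partial^nR=n!\,R(\Delta_\alpha R)^n$ it follows that for $1\le n\le4$
\[
|\partial^nR_{kk}|\le Cr_\alpha^n\pi_k,\qquad\pi_k=\frac{|R_{ik}|^2}{R_{ii}}+\frac{|R_{jk}|^2}{R_{jj}}\le2R_{kk}.
\]
Likewise $|\partial^n\sigma^l\Tr R^l|\le Cr_\alpha^n\sigma\sum_k\pi_k$. To see this, note that each term is a cyclic product of $n$ factors $\Delta_\alpha$ and $n$ powers of $R$, at least one with exponent two or more. Bound that power $R^q$ by $C\sigma^{2-q}R^2$, and each of the others by $C\sigma^{1-q}R$.

The quantities $V_2,V_3,V_4$ are sums of positive monomials in the $R_{kk}$. So their $n$th derivatives through $R$ are at most $Cr_\alpha^n\sum b_k\pi_k=Cr_\alpha^n(\kappa_i+\kappa_j)$. The explicit factor $\xi_\alpha^6$ in $V_4$ contributes at most $Cr_\alpha^n(\xi_\alpha r_\alpha)^2$, since $|\xi_\alpha|r_\alpha\le1/10$. By the chain rule,
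\begin{equation}\label{fourth}
|\partial^4F|\le Cr_\alpha^4\big(\kappa_i+\kappa_j+\min(1,\sigma^2\xi_\alpha^2)\big).
\end{equation}

Let $\hat\xi$ be obtained from a point $\xi$ of the support by replacing $\xi_\alpha$ with any number of modulus at most a constant $C_0$. Since $2r_\alpha|\xi_\alpha-\hat\xi_\alpha|\le1/2$ for small $\sigma$, the new resolvent satisfies $R/2\le\hat R\le2R$. In particular $\hat\xi\in\mathcal G$. The identity $R=\hat R+(\xi_\alpha-\hat\xi_\alpha)\hat R\Delta_\alpha R$ gives $\pi_k\le C\hat\pi_k$, and therefore $\kappa_i+\kappa_j\le C(\hat\kappa_i+\hat\kappa_j+\xi_\alpha^6r_\alpha^6)$. So \eqref{fourth} holds at every $\xi$ with $r_\alpha,\kappa_i,\kappa_j$ evaluated at $\hat\xi$, and with an extra factor $1_{\mathcal G}(\hat\xi)$.

Let $\xi^u$ have independent coordinates, each distributed as $\xi_\alpha$ with probability $u$ and as $\xi'_\alpha$ otherwise. Then $\frac d{du}\E F(\xi^u)$ is the sum over $\alpha$ of the change in $\E F$ when the law of that coordinate is switched from $\xi'_\alpha$ to $\xi_\alpha$. Expand in this coordinate about zero. The terms up to third order cancel. Bound the remainder by the last form of \eqref{fourth}, and average $\hat\xi_\alpha$ over the law of $\xi^u_\alpha$ conditioned on $|\xi_\alpha^u|\le C_0$. That event has probability at least $1/2$ if $C_0$ is large. By \eqref{sum},
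\[
\Big|\frac d{du}\E F(\xi^u)\Big|\le C\,\E\,1_{\mathcal G}(\xi^u)\sum_\alpha r_\alpha^4(\kappa_i+\kappa_j+\delta)\le C(\sigma+\delta).
\]
Here $\delta$ is the supremum of $\E y^4\min(1,\sigma^2y^2)$ over the variables $y=\xi_\alpha,\xi_\alpha'$. It tends to zero by uniform integrability.
\end{proof}

\subsection{The limit theorem}

\begin{theorem}\label{main}
Let $H$ be as in \eqref{model}, with $E,\sigma,\theta$ given by \eqref{var} and \eqref{par}, and suppose that $\sigma\to0$. Then for every $k$ and every bounded continuous $f$ on $[-\infty,\infty)^k$,
\[
\E f\Big(\frac{\lambda_1(H)-E}\sigma,\dots,\frac{\lambda_k(H)-E}\sigma\Big)-\int f\,d\cA_\theta\to0 .
\]
In particular \eqref{res} holds, and $\sup_x|\Pp(\lambda_1(H)\le E+\sigma x)-\cA_\theta(\lambda_1\le x)|\to0$.
\end{theorem}

\begin{proof}
By compactness and Proposition \ref{family} we may assume that $\theta\to\theta^\infty$. Given $\eps$, take $x$ and $C$ from Proposition \ref{divisible}. Choose a cutoff $0\le\chi(V_1,\dots,V_4)\le1$, of the kind allowed in Proposition \ref{swap}, equal to one on the event described there. Then $\liminf\E\chi\ge1-\eps$ for $H'$, and hence also for $H$.

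As in Proposition \ref{family}, $f$ can be uniformly approximated on the support of $\chi$ by polynomials in the $\sigma^l\Tr R^l$, $l\ge3$. So by Proposition \ref{swap} the means of $f$ for $H$ and $H'$ differ by at most $2\eps\|f\|_\infty+o(1)$. Proposition \ref{divisible} identifies the limit. The last assertion follows because $\lambda_1$ has no atoms under $\cA_{\theta^\infty}$.
\end{proof}

\subsection{The Gaussian case}

\begin{prop}\label{converse}
Suppose $H$ is Gaussian. Then $\sigma\to0$ if and only if $\lambda_1(H)-a_N\to0$ in probability for some constants $a_N$.
\end{prop}

\begin{proof}
Theorem \ref{main} gives one direction. For the other, take the $x_\alpha$ linear, so that $H$ has the law of $H_0+\sqrt tG$. Let $E_*,w_*,\sigma_*$ be as in \eqref{source} for the source $H_0$ and $T=t$. By Proposition \ref{family} and compactness, the probability under $\cA_\theta$ that $\lambda_1$ lies in a short interval is small, uniformly in $\theta$. So the hypothesis forces $\sigma_*\to0$ in probability.

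Since $\|(w_*-H_0)^{-1}\|\le\sigma_*/t$, it follows that $w_*-\omega\to\infty$ in probability. This difference is Lipschitz in $H_0$, so it has bounded variance and its mean $\ell$ tends to infinity. Apply Lemma \ref{dyson} to $H_0$ at $z=\bar\omega+\ell$. The matrix $z-A-\cS_0[\bar R]$ is positive, because its product with $\bar R>0$ is $1+\cE$ and $\|\cE\|\to0$. Its inverse $\tilde M=\bar R(1+\cE)^{-1}$ satisfies $\|\tilde M\|\to0$ and $\|\tilde M-\bar R\|_1\to0$. Thus
\[
\tilde M^{-1}+A+\cS[\tilde M]=z+t\Tr\bar R+o(1).
\]
The function $x+t\Tr(x-H_0)^{-1}$ is $1$-Lipschitz for $x\ge\omega$, so $z+t\Tr\bar R\le\E E_*+C$. Taking the trace against $\rho$ and using \eqref{MDE}, we obtain
\begin{equation}\label{convex}
\Tr L(M-\tilde M)\tilde M^{-1}(M-\tilde M)\le\E E_*-E+C .
\end{equation}

To bound the right side, put $M_\zeta=(M^{-1}+\zeta L)^{-1}$ for a large constant $\zeta$. Then $L^{1/2}M_\zeta L^{1/2}=P(1+\zeta P)^{-1}$, so that $M_\zeta\le M$, $M_\zeta LM_\zeta\le\rho$ and $\|M_\zeta\|_3\le K\sigma_0$. Put $w'=E-t\Tr M+K\zeta$ and $A'=w'-M_\zeta^{-1}-\cS_0[M_\zeta]$. By \eqref{MDE}, $A'\ge A$. Proposition \ref{global} applies to $A',M_\zeta,w'$ with $\sigma_0$ in place of $\sigma$. Since $E_*$ is an increasing function of the source, and is defined as a minimum, we get $\E E_*\le w'+t\Tr M_\zeta+C\le E+C'$.

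Now \eqref{convex} gives $\|M-\tilde M\|_2^2\le C\|\tilde M\|\to0$. Hence $\|M\|\to0$, and $\sigma\to0$ by \eqref{sizes}.
\end{proof}

\begin{cor}\label{classify}
Let $H^{\rm G}$ be the Gaussian matrix with the mean and covariance of $H$. Suppose that $b_N\downarrow0$, or merely that $b_N>0$ tends to zero, and that $((\lambda_j(H^{\rm G})-a_N)/b_N)_{j\le k}$ converges in law, with finite and non-constant first coordinate. Then the limit is an affine image of a marginal of some $\cA_\theta$, and $((\lambda_j(H)-a_N)/b_N)_{j\le k}$ has the same limit.
\end{cor}

\begin{proof}
The two matrices have the same $E,\sigma,\theta$, and $\sigma\to0$ by Proposition \ref{converse}. Pass to a subsequence on which $\theta$ converges. By Theorem \ref{main} and the convergence of types, $\sigma/b_N$ has a positive finite limit and $(E-a_N)/b_N$ has a finite limit. Apply Theorem \ref{main} to both matrices.
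\end{proof}

\section{Special cases}

\subsection{The case $\theta\to0$}
By \eqref{sizes}, $\sigma^2\le K\theta_1$. Also the $p_i^2$ are comparable to the eigenvalues of $\rho$. So Theorem \ref{main} gives the Airy process, and the Tracy--Widom law, under the single condition
\[
\|\rho\|^{3/2}\big/\Tr\rho^{3/2}\to0 .
\]
H\"older's inequality gives $\sigma\ge cN^{-1/6}$. It is therefore enough that $\|M\|=o(N^{-1/6})$. In the present units, the boundedness assumption of \cite{AEKS} reads $\|M\|=O(N^{-1/2})$.

Suppose that $Z=0$ and $A=\diag(a_i)$, and write $s_{ij}=\E|X_{ij}|^2$. By concavity and symmetry under changes of sign, $\rho$ can be taken diagonal. Then \eqref{var} is a maximum over probability vectors:
\[
E=\max_\rho\sum_i(a_i\rho_i+2p_i),\qquad p_i=\Big(\rho_i\sum_js_{ij}\rho_j\Big)^{1/2}.
\]

\subsection{The case $A=0$}
By construction every $\cA_\theta$ is a limit for perturbations of the mean alone. The variances alone do as much.

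\begin{prop}
Every $\cA_{\theta^\infty}$, $\theta^\infty\in\cT$, is the limit in \eqref{res} for a sequence with $A=Z=0$ and $1/2\le s_{ij}\le4$.
\end{prop}

\begin{proof}
Approximate $\theta^\infty$ by $\theta\in\cT_0$ consisting of $r$ terms followed by $n$ equal smaller terms $\eps$. Let $n$ grow so fast that $T\to\infty$ and $n\eps^2/T\to1$. Put $q_i=\theta_i/\sqrt T$ and $g=\sum q_i$, so that $\sum q_i^2=1$ and $q_ig\ge n\eps^2/T$. Take
\[
s_{ij}=y_iy_j,\qquad y_i=\frac{2q_ig}{1+q_ig}\in[1-o(1),2].
\]
Then \eqref{MDE} is solved by $E=2g$, $M=\diag(q_i/y_i)$ and $\rho$ proportional to $\diag(q_i^2/y_i)$. We find $p_i=q_i/\sum_j(q_j^2/y_j)$. So \eqref{par} returns $\theta$, and $\sigma\asymp T^{-1/2}\to0$.
\end{proof}

\subsection{Bordered matrices}
For invertible $J$, the matrices $H-z$ and $J(H-z)J^*$ have the same number of positive eigenvalues. Since the mean in Theorem \ref{main} is arbitrary, the theorem therefore also applies to variances comparable to $y_iy_j$, for any positive weights $y_i$. It evaluates $\Pp(\lambda_1\le z)$ whenever the scale of the transformed matrix tends to zero. We carry this out for bordered matrices.

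We recall the following from \cite[Theorems 1.2 and 1.6]{BV}. Let $W$ be self-adjoint of fixed size $r$, and add $\sqrt N-N^{1/6}(W+o(1))$ to the $r\times r$ corner of the $N\times N$ matrix $G$. Then $(N^{1/6}(\lambda_j-2\sqrt N))_{j\ge1}$ converges to a law $\mathcal B_W$, which is continuous in $W$. The distribution function $F(x;W)$ of its first coordinate is continuous. It tends to zero as $W\to-\infty$, and to the Tracy--Widom distribution function as $W\to+\infty$. By Corollary \ref{classify}, each $\mathcal B_W$ is an affine image of a law $\cA_\theta$.

Now fix $r$ and consider the matrix of size $N+r$
\begin{equation}\label{border}
H=\begin{bmatrix}c\sqrt N+\sqrt v\,G_r&\sqrt v\,V^*\\ \sqrt v\,V&X_N\end{bmatrix}.
\end{equation}
Here $G_r$ is an $r\times r$ GOE or GUE matrix. The coordinates $\xi_\alpha$ in $V$ and $X_N$ are independent of one another and of $G_r$. They are centred, with variance one and uniformly integrable fourth powers. For complex Gaussian entries this is $\sqrt2$ times the $r$-bordered GUE of \cite{BFF}, with variance parameter $v$ and mean $c\sqrt{N/2}$. The numbers $c\in\mathbb R$ and $v>0$ may depend on $N$.

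\begin{prop}\label{bord}
{\rm(a)} If $N^{1/3}v\to\infty$ and $N^{1/3}(2-c-v)/v\to w\in\mathbb R$, then $(N^{1/6}(\lambda_j-2\sqrt N))_{j\ge1}$ converges to $\mathcal B_W$, where $W$ is $w$ times the $r\times r$ identity.

{\rm(b)} If $N^{1/3}v\to\kappa\in(0,\infty)$ and $N^{2/3}(c+v-2)\to a\in\mathbb R$, then
\begin{equation}\label{new}
\Pp\big(\lambda_1\le2\sqrt N+xN^{-1/6}\big)\to\E\,F\Big(x;\frac{x-a-\sqrt\kappa\,G_r}\kappa\Big).
\end{equation}
For fixed $a$ and small $\kappa$, this is not an affine image of the law of $\lambda_1$ under any $\cA_\theta$.
\end{prop}

\begin{proof}
Put $z=2\sqrt N+xN^{-1/6}$, and divide the first $r$ rows and columns of $H-z$ by $\sqrt v$. The result is $\tilde H-z$, where $\tilde H$ has blocks $V$ and $X_N$ and corner $\sqrt N-N^{1/6}W_N(x)$, with
\[
W_N(x)=N^{1/3}\frac{2-c-v}v+\frac x{N^{1/3}v}-\frac{G_r}{(N^{1/3}v)^{1/2}}-\frac x{N^{1/3}} .
\]
Thus $\lambda_j(H)\le z$ if and only if $\lambda_j(\tilde H)\le z$. Given $G_r$, the matrix $W_N(x)$ has a limit $W$. It is $w$ in case (a), and $(x-a-\sqrt\kappa\,G_r)/\kappa$ in case (b).

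Let $G_r'$ be an independent copy of $G_r$, and let $\delta>0$. With probability tending to one, the corner of $\tilde H$ lies between the two matrices $\sqrt N-N^{1/6}(W\pm\delta)+G_r'$. With these corners the matrix has the mean and covariance of a perturbed GOE or GUE, so by Corollary \ref{classify} its limit is $\mathcal B_{W\pm\delta}$. Monotonicity of the eigenvalues, followed by $\delta\to0$, gives \eqref{new}. In case (a) the two comparison matrices do not depend on $x$, so the joint law converges.

As $\kappa\to0$, the law \eqref{new} tends to that of the maximum of $a$ and a Tracy--Widom variable. This is non-constant and has an atom. Suppose that along some sequence $\kappa\to0$ the laws \eqref{new} were affine images of members of our family. By compactness of $\cT$ and the convergence of types, the limit would be one too. This contradicts Proposition \ref{family}.
\end{proof}

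Part (a) covers the cases left aside in \cite{BFF}: any fixed $r$, either sign of the mean, and real matrices. Part (b) concerns the endpoint $c=2$, $v=0$ of the critical line $c+v=2$, which is excluded there. It shows that the lower bound on the variances cannot be dropped from the classification.

Some questions remain. We have not shown that distinct points of $\cT$ give laws that are distinct up to affine maps, so the Tracy--Widom criterion of Section 5.1 is proved only to be sufficient. Proposition \ref{converse} is proved only for Gaussian matrices. Internal edges, and general variance profiles with many zeros, lie outside the present method.

\end{document}
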